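# Intrinsic ergodicity of coupled standard maps

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that coupled standard maps on $\mathbb T^{2n}$, with any number of degrees of freedom and sufficiently strong kicks, have exactly one measure of maximal entropy. This measure is Bernoulli and exponentially mixing. The kicks may have unrelated sizes, and the conclusions persist under $C^2$ perturbations. They also hold for the Berger–Carrasco map. All these results follow from a criterion involving the exterior powers of the derivative, which requires neither a dominated splitting nor more than two derivatives.

## 1. Introduction and results

Coupled standard maps go back to Froeschlé [Fr] and are a basic model of Hamiltonian chaos in several degrees of freedom. In a general form they are the diffeomorphisms
$$F(x,y)=\big(2x-y+\mathbf K\,\Phi(x)+\Psi(x),\ x\big),\qquad (x,y)\in\mathbb T^n\times\mathbb T^n, \tag{1}$$
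where $\Phi,\Psi:\mathbb T^n\to\mathbb R^n$ and $\mathbf K$ is a real matrix. The usual choice is $\Phi_i(x)=\sin 2\pi x_i$ and $\mathbf K=\operatorname{diag}(K_1,\dots,K_n)$, with $\Psi$ the coupling. For $n=1$ and $\Psi=0$ this is the standard map, and Obata [O] proved that its measure of maximal entropy is unique when the kick is large. To our knowledge, the question has remained open for coupled maps in every dimension $2n\ge4$.

We answer it for a larger class of diffeomorphisms, defined as follows.

### 1.1. The class $\mathcal U(c,\eta)$

Fix a splitting $\mathbb R^d=E^+\oplus E^-$ with $0<k=\dim E^+<d$, and an inner product for which it is orthogonal. Let $\Pi$ be the orthogonal projection of $\Lambda^k\mathbb R^d$ onto the line $\Lambda^kE^+$.

**Definition 1.1.** Let $c,\eta\in(0,1)$. A $C^2$ diffeomorphism $f$ of $\mathbb T^d$ belongs to $\mathcal U(c,\eta)$ if there are a number $J>0$ and a function $a:\mathbb T^d\to\mathbb R$ such that:

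- **(H1)** $a$ is $1$-Lipschitz, is invariant under translations by $E^-$, and $\max|a|\ge c$;
- **(H2)** the matrix $N(x)=J^{-1}\Lambda^kDf(x)$ satisfies $\|N\|<1$, $\|DN\|<1$ and $\|N-a\Pi\|<\eta$ everywhere;
- **(H3)** $\|\Lambda^jDf\|<\eta J$ everywhere, for all $0\le j\le d$ with $j\ne k$.

This set is $C^2$ open. The function $a$ may vanish, and near its zeros no cone condition is imposed.

### 1.2. Results

**Definition 1.2** ([BCS1]). Two ergodic hyperbolic measures $\mu,\nu$ are *homoclinically related* if $W^u(x)$ meets $W^s(y)$ transversally for all $x$ and $y$ in some sets of positive $\mu$-measure and positive $\nu$-measure respectively, and the same holds with $\mu$ and $\nu$ exchanged.

**Theorem A.** *Given $c$ and $B>0$, the following holds for all sufficiently small $\eta$ and all $f\in\mathcal U(c,\eta)$. Every ergodic measure with entropy at least $h_{top}(f)-B$ is hyperbolic and has $k$ positive exponents. If $\mu,\nu$ are two such measures, then $W^u(x)$ meets $W^s(y)$ transversally for $\mu$-almost every $x$ and $\nu$-almost every $y$. In particular, $\mu$ and $\nu$ are homoclinically related.*

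Measures of maximal entropy exist for $C^\infty$ maps [N], but can fail to exist in finite smoothness [Mi, Bu]. In our class they always exist, because of the following property introduced by Buzzi, Crovisier and Sarig.

**Definition 1.3** ([BCS2]). A set $P$ is a *$(\chi,\varepsilon)$-Pesin block* if there are a splitting $E^s\oplus E^u$ over its orbit and a constant $C$ such that
$$\max\big(\|Df^j|E^s(f^nx)\|,\ \|Df^{-j}|E^u(f^nx)\|\big)\le Ce^{-\chi j+\varepsilon|n|}$$
for all $x\in P$, $n\in\mathbb Z$ and $j\ge0$. A diffeomorphism $f$ is *strongly positively recurrent* if there is $\chi>0$ with the following property. For every $\varepsilon>0$ there are a Borel $(\chi,\varepsilon)$-Pesin block $P$ and $h_0<h_{top}(f)$ such that $\mu(P)$ is bounded away from zero over all ergodic $\mu$ with $h_\mu(f)>h_0$.

**Theorem B.** *Given $c$ and $B>0$, the following holds for all sufficiently small $\eta$ and all $f\in\mathcal U(c,\eta)$.*

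1. *The map $f$ is strongly positively recurrent and has exactly one measure of maximal entropy $\mu_f$.*
2. *The measure $\mu_f$ is Bernoulli and has exponential decay of correlations for Hölder observables.*
3. *Every Hölder potential $\phi$ with $\max\phi-\min\phi\le B$ has at most one equilibrium state.*
4. *If $f$ preserves Lebesgue measure, then $\dim_H\mu_f\ge d-C/|\log\eta|$, where $C$ depends only on $c$ and the splitting.*

Our main application is the following.

**Corollary C.** *Let $n\ge1$, let $\Phi,\Psi$ be $C^2$, and suppose that $\det D\Phi$ is not identically zero. There is $K_0$ such that, if all singular values of $\mathbf K$ are at least $K_0$, then the map (1) and every diffeomorphism sufficiently $C^2$ close to it have exactly one measure of maximal entropy. This measure is Bernoulli and exponentially mixing.*

No relation between the singular values of $\mathbf K$ is required. Couplings as strong as the kicks are also allowed, since they can be included in $\Phi$. The constant $K_0$ depends on $n$, and we make no claim about infinite lattices.

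**Remark 1.4.** The hypothesis on $\Phi$ cannot be omitted. The product of a standard map with the twist $(x,y)\mapsto(2x-y,x)$ has uncountably many ergodic measures of maximal entropy.

**Remark 1.5.** The maps in Corollary C need not have any dominated splitting. If each $K_i$ is slightly larger than an integer, the uncoupled map has an elliptic fixed point. When its eigenvalues are distinct, it stays elliptic under small symplectic couplings.

Berger and Carrasco [BC] introduced the maps of $\mathbb T^2\times\mathbb T^2$
$$f_q(x,y,w)=\Big(2x-y+\frac q{2\pi}\sin2\pi x+\pi_1(A^qw),\ x,\ A^{2q}w\Big),$$
where $A\in SL(2,\mathbb Z)$ is hyperbolic and $\pi_1$ is the first coordinate.

**Corollary D.** *For every large integer $q$, the conclusion of Corollary C holds on a $C^2$ neighborhood of $f_q$.*

On surfaces, finiteness of the ergodic measures of maximal entropy and strong positive recurrence are known for all $C^\infty$ diffeomorphisms with positive entropy [BCS1, BCS2]. Existence is known for $C^r$ surface diffeomorphisms with large entropy [Bur]. These works use Yomdin theory. In higher dimensions, uniqueness has been obtained for several classes with a dominated splitting, for example by Buzzi and Fisher [BF] and by Liang, Saghin, Yang and Yang [LSYY]. For coupled standard maps, Blumenthal, Xue and Yang [BXY] estimated the Lyapunov exponents after adding noise.

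The closest work is [O], and Theorem A follows its scheme: large entropy gives large exponents, these give large invariant manifolds, and large manifolds intersect. The idea of obtaining manifolds of uniform size at Pliss times, without domination, is due to Crovisier and Pujals [CP] on surfaces. We apply it to the normalized exterior power $N$, which makes the estimates independent of the individual expansion rates. In Theorem B, a count of disks takes the place of Yomdin theory.

## 2. Preliminaries

Throughout, $f\in\mathcal U(c,\eta)$ and $h=h_{top}(f)$. We also write $f$ for a lift to $\mathbb R^d$, and $z^\pm$ for the components of $z\in\mathbb R^d$.

### 2.1. The action on planes

For planes $P,P'$ of equal dimension, with unit multivectors $\xi,\xi'$, let $\angle(P,P')$ be the sine of the angle between $\xi$ and $\xi'$. This is a distance on the Grassmannian. For a $k$-plane $P$ at $x$, set
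$$s(x,P)=|N(x)\xi|\in(0,1).$$
Thus the Jacobian of $Df(x)$ on $P$ is $Js(x,P)$. For a $(d-k)$-plane $P$ at $f(x)$, set
$$s^-(x,P)=|N^-(x)\xi|,\qquad N^-(x)=J^{-1}\det Df(x)\,\Lambda^{d-k}Df(x)^{-1}.$$
By (H2), the number $\Delta(x,x')=\|N(x)-N(x')\|$ satisfies
$$\Delta(x,x')\le\min\big(|x-x'|,\ |a(x)-a(x')|+2\eta\big). \tag{2}$$

**Lemma 2.1.** *Write $s=s(x,P)$, $s'=s(x',P')$ and $\Delta=\Delta(x,x')$. Then:*

- *(a) $\|(Df(x)|P)^{-1}\|\le\eta/s$;*
- *(b) $\angle(Df(x)P,E^+)\le\eta/s$;*
- *(c) $|s-s'|\le\Delta+2\angle(P,P')$;*
- *(d) $\angle(Df(x)P,Df(x')P')\le(\eta\,\angle(P,P')+\Delta)/(ss')$.*

*The same statements hold with $Df(x)^{-1}$, $s^-$, $E^-$ in place of $Df(x)$, $s$, $E^+$.*

*Proof.* The product of the singular values of $Df(x)|P$ is $Js$. The product of the largest $k-1$ of them is at most $\eta J$, by (H3). This gives (a). Item (b) follows from $\|(I-\Pi)N\|\le\eta$, and (c) from $\|N\|\le1$.

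The matrix $N(x)$ is $\eta$-close to one of rank at most one, so its second singular value is at most $\eta$. Hence it multiplies areas of parallelograms in $\Lambda^k\mathbb R^d$ by at most $\eta$. The parallelogram spanned by $N(x)\xi$ and $N(x')\xi'$ therefore has area at most $\eta\angle(P,P')+\Delta$. This is (d).

The wedge product is an isometric duality between $\Lambda^k\mathbb R^d$ and $\Lambda^{d-k}\mathbb R^d$, and
$$N(x)\xi\wedge\zeta=\xi\wedge N^-(x)\zeta. \tag{3}$$
So $N^-$ is the transpose of $N$. Likewise $|\det Df|\,\|\Lambda^{d-k-1}Df^{-1}\|=\|\Lambda^{k+1}Df\|\le\eta J$. The same arguments now apply to the inverse. ∎

### 2.2. Horizontal and vertical disks

Choose $R_0\ge1$ such that every ball of radius $R_0$ meets $\mathbb Z^d$, and put $R=100R_0$.

A *horizontal disk* of radius $\rho$ centered at $z$ is the graph, passing through $z$, of a map
$$g:\{u\in E^+:|u-z^+|\le\rho\}\to E^-,\qquad \|Dg\|\le\tfrac1{10},\quad \operatorname{Lip}(Dg)\le1.$$
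A *vertical disk* is defined with $E^+$ and $E^-$ exchanged, and without the condition on $\operatorname{Lip}(Dg)$. We will use three elementary facts.

- **(D1)** A horizontal and a vertical disk of radius at least $R$ meet transversally in $\mathbb T^d$. To see this, translate their centers to within $R_0$ of each other and apply the contraction principle.
- **(D2)** Two horizontal disks that lie in one embedded $k$-manifold and share a point agree over the intersection of their domains.
- **(D3)** On a horizontal disk $\Gamma$, the tangent plane is $d$-Lipschitz and $s(z,T_z\Gamma)\ge2^{-k}|a(z)|-\eta$.

### 2.3. Hyperbolic measures

Let $\mu$ be ergodic. By Ruelle's inequality [R1], $h_\mu(f)$ is at most the sum of the positive exponents.

Suppose that $\mu$ is hyperbolic. For almost every $x$, the Pesin manifolds $W^u(x)$ and $W^s(x)$ are injectively immersed $C^{1,1}$ manifolds tangent to the Oseledets spaces. Their local size and the Lipschitz constant of their tangent planes are controlled by measurable functions [R2]. We write $d^u$ for the intrinsic distance in $W^u(x)$, and $W^u_\rho(x)$ for the ball of radius $\rho$ about $x$.

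Let $\mu^u_x$ be the conditional measures for an increasing measurable partition subordinate to $W^u$, and set
$$V(x,n,\varepsilon)=\{y\in W^u(x):d^u(f^tx,f^ty)<\varepsilon\text{ for }0\le t<n\}.$$
Ledrappier and Young [LY, §7.2] proved that almost everywhere
$$\lim_{\varepsilon\to0}\liminf_{n\to\infty}-\frac1n\log\mu^u_x\big(V(x,n,\varepsilon)\big)=h_\mu(f). \tag{4}$$

### 2.4. Criteria for uniqueness and existence

The next two results hold for $C^2$ diffeomorphisms of closed manifolds of any dimension.

**Theorem 2.2.** *Two homoclinically related ergodic hyperbolic equilibrium states of a Hölder potential coincide. An ergodic hyperbolic measure of maximal entropy is isomorphic to the product of a Bernoulli shift and a finite cyclic permutation.*

The first statement is the criterion of [BCS1, Corollary 3.3 and §1.6], combined with Ben Ovadia's coding [Be1, Be2]. It is stated in arbitrary dimension in [LSYY, §2.4]. The second statement follows from [Be1] and [S].

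**Theorem 2.3** ([BCS2]). *A strongly positively recurrent diffeomorphism with positive entropy has an ergodic measure of maximal entropy. Any such measure that is mixing has exponential decay of correlations for Hölder observables.*

## 3. Proof of Theorem A

### 3.1. Good points and plan of the proof

The proof rests on three propositions. The first produces large disks. Call an immersed $C^{1,1}$ manifold $W$ *$m$-regular at $w$* if the closed intrinsic ball of radius $2^{-m}$ about $w$ is compact and the tangent plane is $d2^m$-Lipschitz on it.

**Proposition 3.1.** *Fix $b\in(0,1)$ and let $\eta$ be small enough. Let $W$ be $m$-regular at $w$, with $m\ge1$.*

1. *Suppose that $\dim W=k$, and put $\sigma_j=s(f^{m-j}w,Df^{m-j}T_wW)$. If $\sigma_1\cdots\sigma_j\ge b^j$ for $1\le j\le m$, then $f^mW$ contains a horizontal disk of radius $10R$ centered at $f^mw$. For $j\le m$, the map $f^{-j}$ multiplies lengths in this disk by at most $(2\eta/b)^j$. On its preimage in $W$, the Jacobian of $f^m$ is within a factor $2$ of $J^m\sigma_1\cdots\sigma_m$.*
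2. *Suppose that $\dim W=d-k$, and put $\sigma_j=s^-(f^{j-1-m}w,Df^{j-m}T_wW)$. Under the same inequalities, $f^{-m}W$ contains a vertical disk of radius $10R$ centered at $f^{-m}w$. On this disk $|a|\ge b/2$, and $f^j$ multiplies lengths by at most $(2\eta/b)^j$ for $j\le m$.*

The second proposition relates disks to entropy. Let $Z_m$ be the largest integer such that every horizontal disk of radius $R$ contains $Z_m$ pairwise disjoint sets, each mapped by $f^m$ onto a horizontal disk of radius $2R$.

**Proposition 3.2.** *We have $Z_m\le e^{mh}$. Moreover, there is $C_1>0$, depending only on $c$ and the splitting, such that $Z_1\ge e^{-C_1}J$ for small $\eta$. In particular*
$$h\ge\log J-C_1. \tag{5}$$

Now fix
$$\tau=16(B+C_1+1),\qquad b=e^{-\tau}.$$
On the Borel set of Lyapunov regular points with $k$ positive and $d-k$ negative exponents, define
$$\omega(x)=-\log s(x,E^u(x))-\log s^-(x,E^s(fx))\ge0.$$

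**Definition 3.3.** Such a point $x$ is *good* if, for every $j\ge1$,
$$\sum_{t=0}^{j-1}\omega(f^tx)\le\tau j\qquad\text{and}\qquad\sum_{t=1}^{j}\omega(f^{-t}x)\le\tau j.$$
The set of good points is denoted by $G$.

**Proposition 3.4.** *Let $\eta$ be small and let $\mu$ be ergodic with $h_\mu(f)\ge h-B$. Then $\mu$ is hyperbolic with $k$ positive exponents, and $\mu(G)\ge1/2$. For almost every $x\in G$, the manifold $W^u(x)$ contains a horizontal disk and $W^s(x)$ contains a vertical disk, both of radius $10R$ and centered at $x$. They are contracted by $(2\eta/b)^j$ under $f^{-j}$ and $f^j$ respectively, for all $j\ge1$, and $|a|\ge b/2$ on the vertical disk.*

*Proof of Theorem A.* Since $Z_1\ge1$, the image of a horizontal disk of radius $R$ contains another one. For $\mu$-almost every $x$, the backward orbit visits $G$. Hence $W^u(f^tx)$ contains a horizontal disk of radius $R$ for every $t\ge0$. For $\nu$-almost every $y$ there is $t\ge0$ with $f^ty\in G$. By (D1), $W^u(f^tx)$ meets $W^s(f^ty)$ transversally. Applying $f^{-t}$ finishes the proof. ∎

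### 3.2. Proof of Proposition 3.1

Put $Q_j=\sigma_1\cdots\sigma_j$, $Q_0=1$ and $\kappa=4\eta/b^3$. Note that $\sigma_j\ge Q_j\ge b^j$. In this proof $C$ depends only on $b$ and the splitting.

**Part (1).** Let $\gamma$ be a path in $f^mW$ of length at most $11R$, starting at $f^mw$. Assume for the moment that

> $(*)$ $f^{-m}\gamma$ lies in the ball of radius $2^{-m}$ about $w$, and for $1\le j\le m$ the tangent planes of $f^{m-j}W$ along $f^{-j}\gamma$ satisfy $s\ge\sigma_j/2$.

Take a subpath of length $L$. Let $l_j$ be the length of its image under $f^{-j}$, and let $\varphi_j$ be the distance between the tangent planes at the ends of this image. Lemma 2.1(a) gives
$$l_j\le(2\eta)^jL/Q_j\le(2\eta/b)^jL. \tag{6}$$
Regularity gives $\varphi_m/Q_m^2\le d\kappa^mL$. By Lemma 2.1(d) and (2),
$$\frac{\varphi_{j-1}}{Q_{j-1}^2}\le4\eta\,\frac{\varphi_j}{Q_j^2}+\frac{4l_j}{Q_j^2}\le\frac{\varphi_j}{Q_j^2}+4\kappa^jL. \tag{7}$$
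Summing, we obtain
$$\varphi_j\le C\kappa^{\max(j,1)}L\qquad(0\le j\le m). \tag{8}$$
By Lemma 2.1(c), along $f^{-j}\gamma$ we therefore have
$$|s/\sigma_j-1|\le C(\kappa/b)^j\le\eta^{j/2}. \tag{9}$$

For small $\eta$, estimates (6) and (9) strictly improve $(*)$. Applying them to initial segments of $\gamma$ and using continuity, we conclude that $(*)$ holds for every $\gamma$.

Thus the closed intrinsic ball of radius $11R$ about $f^mw$ is compact. Its tangent planes are $2\eta/b$-close to $E^+$ by Lemma 2.1(b), and are $C\kappa$-Lipschitz by (8). Lifting radial segments of $E^+$ gives the required horizontal disk. The length and Jacobian estimates follow from (6) and (9).

**Part (2).** Repeat the argument for $f^{-1}$, with $\gamma\subset f^{-m}W$. The only change is that $\Delta$ in the $j$-th step is now evaluated on $f^{j-1}\gamma$.

For $j\ge2$ this replaces $l_j$ by $l_{j-1}$ in the first inequality of (7). We still obtain $\varphi_j\le C\kappa^jL$ for $j\ge1$. For $j\ge2$, the relative error in (9) is then at most $C(\kappa/b)^{j-1}$.

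For $j=1$, condition $(*)$ and Lemma 2.1(b) show that $\gamma$ makes an angle at most $C\eta$ with $E^-$. By (H1), $a$ varies by at most $C\eta$ along $\gamma$. The second bound in (2) gives $\Delta\le C\eta$, so the relative error is at most $C\eta$.

Again $(*)$ improves, and we conclude as before. Finally, $|a|\ge\sigma_1-C\eta\ge b/2$ on the disk. ∎

### 3.3. Proof of Proposition 3.2

Start with a horizontal disk of radius $R$. Inside its $m$-th image choose $Z_m$ disjoint horizontal disks of radius $2R$. Keep their concentric subdisks of radius $R$, and repeat the construction in each of these. After $i$ steps we obtain $Z_m^i$ itineraries, each realized by a point of the initial disk.

Consider two such points, just before the first step at which their itineraries differ. They lie in one horizontal disk, and every path joining them in this disk has an $m$-th image of length at least $R$. Their distance at that time is therefore at least $\varepsilon=\frac R2\|Df\|_\infty^{-m}$. So a compact subset of $\mathbb R^d$ contains an $(mi,\varepsilon)$-separated set with $Z_m^i$ elements, for every $i$. The lift has the same Bowen entropy as $f$ [W, Theorem 8.12], and hence $Z_m\le e^{mh}$.

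Next let $\Gamma$ be any horizontal disk of radius $R$. By (H1) and periodicity, $|a|\ge c/2$ on a subdisk $\Omega\subset\Gamma$ of radius $c/2$ whose center is within $2R_0$ of that of $\Gamma$. By (D3), $s\ge b_0:=2^{-k-2}c$ on $\Omega$.

Apply Proposition 3.1(1), with $m=1$ and constant $b_0$, at each $z\in\Omega$. Let $V_z^\rho\subset\Gamma$ be the preimage of the resulting disk of radius $\rho$ centered at $f(z)$. Choose a maximal family of pairwise disjoint sets $V_z^{2R}$. By (D2), the corresponding sets $V_z^{4R}$ cover $\Omega$. Each has volume at most $C/J$, where $C$ depends only on $c$ and the splitting. The family therefore has at least $e^{-C_1}J$ members. ∎

### 3.4. Proof of Proposition 3.4

Let $\lambda_1\ge\dots\ge\lambda_d$ be the exponents of $\mu$, and put $S_j=\lambda_1+\dots+\lambda_j$, with $S_0=0$. By (H2) and (H3),
$$S_k\le\log J,\qquad S_j\le\log(\eta J)\quad(j\ne k).$$
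Ruelle's inequality and (5) give $\max_jS_j\ge h_\mu(f)\ge\log J-B-C_1$. For small $\eta$ the maximum must be $S_k$, and
$$\min(\lambda_k,-\lambda_{k+1})\ge h_\mu(f)-\log(\eta J)>0. \tag{10}$$

Each of the two terms of $\omega$ has integral $\log J-S_k\le B+C_1$. The maximal ergodic inequality, applied to $f$ and to $f^{-1}$, gives
$$\mu(\mathbb T^d\setminus G)\le4(B+C_1)/\tau\le1/2.$$

By Poincaré recurrence, for almost every $x$ there are arbitrarily large $m$ such that $W^u(f^{-m}x)$ is $m$-regular at $f^{-m}x$. If $x\in G$, Proposition 3.1(1) applies for all these $m$. In the same way, Proposition 3.1(2) applies to $W^s(f^mx)$ for arbitrarily large $m$. This gives the two disks. ∎

## 4. Proof of Theorem B

We show that a measure of nearly maximal entropy spends little time in long gaps between visits to $G$.

Let $\mu$ be ergodic with $h_\mu(f)\ge h-B$. In §4.1 and §4.2 we discard an invariant null set, so that every orbit visits $G$ infinitely often in both directions and Proposition 3.4 applies at each visit. Constants denoted by $C$ depend only on $c$, $B$ and the splitting.

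### 4.1. Counting returns

**Lemma 4.1.** *If $y\in G$ has first return time $\ell\ge2$ to $G$, then the Jacobian of $Df^\ell$ on $E^u(y)$ is at most $2e^{(h-1)\ell}$.*

*Proof.* Call an interval of integers *heavy* if the average of $\omega(f^ty)$ over it exceeds $\tau$. The point $f^ty$ is good exactly when no heavy interval contains $t-1$ or $t$. Hence no heavy interval contains $0$ or $\ell-1$, and the heavy intervals inside $[0,\ell-1]$ cover at least $(\ell-1)/2$ integers. Choose a subfamily with the same union and overlap at most two. We get
$$\sum_{t=0}^{\ell-1}\omega(f^ty)\ge\tau(\ell-1)/4\ge\tau\ell/8.$$

Let $Q$ and $Q^-$ be the products of $s(f^ty,E^u)$ and of $s^-(f^ty,E^s)$ over $0\le t<\ell$. We have shown that $QQ^-\le e^{-\tau\ell/8}$.

Put $v=|\xi^u\wedge\xi^s|$, where $\xi^u,\xi^s$ are the unit multivectors of the Oseledets spaces. By (3), $Q\,v(f^\ell y)=Q^-v(y)$. On $G$, the spaces $E^u,E^s$ are $\eta/b$-close to $E^+,E^-$, so $1/2\le v\le1$ there. Thus $Q\le2Q^-$ and $Q\le2e^{-\tau\ell/16}$. The Jacobian equals $J^\ell Q$, and the lemma follows from (5) and the choice of $\tau$. ∎

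**Lemma 4.2.** *Let $x\in G$, $\ell\ge1$ and $X\subset W^u_1(x)\cap G\cap f^{-\ell}G$. Suppose that $f^\ell X$ is $1$-separated for $d^u$. Then:*

1. *$\#X\le Ce^{h\ell}$;*
2. *if $\ell\ge2$ is the first return time to $G$ of every point of $X$, then $\#X\le Ce^{(h-1)\ell}$.*

*Proof.* We begin with (2). The open unstable balls of radius $1/2$ about the points of $f^\ell X$ are disjoint. Their preimages lie in $W^u_2(x)$. By Proposition 3.1(1) and Lemma 4.1, each preimage has volume at least $C^{-1}e^{-(h-1)\ell}$. This proves (2).

For (1), the horizontal disk of radius $6R$ in $W^u(f^\ell x)$ about a point of $f^\ell X$ contains at most $C$ points of $f^\ell X$. After reducing $X$ by a bounded factor, we may assume that each such disk contains only one. We will prove that $\#X\le Z_\ell$, which suffices by Proposition 3.2.

Let $\Gamma$ be any horizontal disk of radius $R$. Translate it by $\mathbb Z^d$ so that its center is within $R_0$ of $x$. Over the ball of radius $R/2$ about $x^+$, interpolate linearly between the horizontal disk in $W^u(x)$ and $\Gamma$. This gives horizontal disks $\Gamma_\theta$, $0\le\theta\le1$, with $\Gamma_0\subset W^u(x)$ and $\Gamma_1\subset\Gamma$.

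For $y\in X$, the vertical disk in $W^s(y)$ meets $\Gamma_\theta$ in a single point $y(\theta)$. This point is within $5R_0$ of $x$ and depends continuously on $\theta$. Moreover $y(0)=y$, and
$$l_t:=|f^ty(\theta)-f^ty|\le C(2\eta/b)^t. \tag{11}$$

**Claim 1.** *Proposition 3.1(1) applies to $\Gamma_\theta$ at $y(\theta)$, with $m=\ell$ and constant $b_1=2^{-k-2}b$.*

Let $s_t$ and $s'_t$ be the values of $s$ along the orbits of $E^u(y)$ and of $T_{y(\theta)}\Gamma_\theta$. Let $\varphi_t$ be the distance between these planes at time $t$. Since $y$ is good, $s_0\cdots s_{t-1}\ge b^t$, and in particular $s_t\ge b^{t+1}$. Since $|a|\ge b/2$ on the vertical disk, (D3) gives $s_0'\ge b_1$. Lemma 2.1(b) then gives $\varphi_1\le C\eta$.

We prove by induction on $t\ge1$ that
$$\psi_t:=(s_0\cdots s_{t-1})^2\varphi_t\le\eta^{t/3}\qquad\text{and}\qquad s'_t\ge s_t/2.$$
The first inequality holds for $t=1$. At any $t$ it implies the second, because Lemma 2.1(c) gives
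$$|s_t'-s_t|\le l_t+2(\eta^{1/3}/b^2)^t\le b^{t+1}/2.$$
Given both inequalities, Lemma 2.1(d) and (11) yield
$$\psi_{t+1}\le2\eta\psi_t+2l_t\le\eta^{(t+1)/3}.$$
This closes the induction. As $f^\ell y$ is good, we obtain $s'_{\ell-j}\cdots s'_{\ell-1}\ge b_1^j$ for $1\le j\le\ell$, proving the claim.

For $\rho\le10R$, let $V_y^\rho(\theta)\subset\Gamma_\theta$ be the preimage of the resulting disk of radius $\rho$ centered at $f^\ell y(\theta)$. It is parametrized by an inverse branch of the local diffeomorphism $z\mapsto(f^\ell z)^+$ on $\Gamma_\theta$, and so it varies continuously with $\theta$.

**Claim 2.** *The sets $V_y^{2R}(1)$, $y\in X$, are pairwise disjoint.*

Suppose that those of $y$ and $y'$ meet. By (D2), $y'(1)\in V_y^{4R}(1)$. By (11), for every $\theta$ we then have
$$|(f^\ell y(\theta))^+-(f^\ell y'(\theta))^+|<5R.$$
Thus $y'(\theta)$ never lies on the boundary of $V_y^{6R}(\theta)$. By continuity, $y'\in V_y^{6R}(0)$. Our reduction of $X$ forces $y'=y$, proving the claim.

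Since $\Gamma$ was arbitrary, the two claims give $Z_\ell\ge\#X$. ∎

### 4.2. Long gaps cost entropy

A *gap* of an orbit is an interval $[t,t')$ between consecutive visits to $G$. For $M\ge2$, let $L_M$ be the set of points for which the gap containing $0$ has length greater than $M$.

**Proposition 4.3.** *There is a function $\delta(M)\to0$, independent of $\mu$, such that*
$$\mu(L_M)\le h-h_\mu(f)+\delta(M).$$

*Proof.* Write $\beta=\mu(L_M)$ and fix $\gamma>0$. By (4) and the ergodic theorem, there are $\varepsilon>0$, $n_0$ and a set $Y\subset G$ of positive measure such that, for $y\in Y$ and $n\ge n_0$,
$$\mu^u_y\big(V(y,n,\varepsilon)\big)\le e^{-n(h_\mu(f)-\gamma)},\qquad\#\{0\le t<n:f^ty\in L_M\}\ge n(\beta-\gamma).$$
Choose $x\in Y$ and a set $Y'\subset Y\cap W^u_1(x)$, contained in the partition element of $x$, with $\mu^u_x(Y')>0$. Put $Y_n=Y'\cap f^{-n}G$. Every point of $Y'$ lies in infinitely many $Y_n$, so
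$$\sum_n\mu_x^u(Y_n)=\infty. \tag{12}$$

Classify the points of $Y_n$ by the positions in $[0,n)$ of their gaps of length greater than $M$. There are at most $n/M$ such gaps. For large $n$, the number of classes is therefore at most
$$\Big(\sum_{i\le n/M}\binom{n+1}{i}\Big)^2\le e^{n\delta_1(M)},\qquad\text{where }\delta_1(M)\to0.$$

Fix a class. Its long gaps and the intervals between them divide $[0,n)$ into at most $2n/M+1$ intervals, whose endpoints are all good times. At each endpoint, cover the image of the class by unstable balls of radius $1$, using a maximal separated set in the image of each previous ball. Lemma 4.2(2) bounds the number of new balls for a long gap, and Lemma 4.2(1) does so for any other interval. Hence the $n$-th image of the class is covered by at most
$$C^{2n/M+1}e^{n(h-\beta+\gamma)}$$
unstable balls of radius $1$ centered at good points.

All backward iterates contract these balls. The part of $Y_n$ in the preimage of one of them is therefore covered by at most $C_\varepsilon$ sets $V(y,n,\varepsilon)$ with $y\in Y_n$. Put $\delta(M)=\delta_1(M)+2M^{-1}\log C$. For large $n$ we obtain
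$$\mu_x^u(Y_n)\le C\,C_\varepsilon\exp\big(n\,[\,h-\beta-h_\mu(f)+\delta(M)+2\gamma\,]\big).$$
By (12), the expression in square brackets is nonnegative. Let $\gamma\to0$. ∎

### 4.3. Strong positive recurrence and conclusion

Let $L=\max(\|Df\|_\infty,\|Df^{-1}\|_\infty)$. For a point $x$ whose orbit visits $G$ infinitely often in both directions, let $g_x(n)$ be the length of the gap containing $n$.

By Lemma 2.1(a), at a good point both $\|Df^{-j}|E^u\|$ and $\|Df^j|E^s\|$ are at most $(\eta/b)^j\le2^{-j}$. Passing to the preceding or the following good time gives
$$\max\big(\|Df^j|E^s(f^nx)\|,\ \|Df^{-j}|E^u(f^nx)\|\big)\le(2L)^{g_x(n)}2^{-j}.$$

Given $\varepsilon>0$, put $\alpha=\min(1,\varepsilon/\log 2L)$ and choose $M$ with $\delta(M)\le\alpha/40$. The Borel set
$$P=\{x:g_x(n)\le M+\alpha|n|\text{ for all }n\in\mathbb Z\}$$
is a $(\log2,\varepsilon)$-Pesin block, and it does not depend on $\mu$.

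Suppose that $g=g_x(n)>M+\alpha|n|$ for some $n$. The corresponding gap lies in the interval $[-|n|-g,|n|+g]$, which has at most $5g/\alpha$ elements. So the orbit of $x$ visits $L_M$ with frequency at least $\alpha/5$ in a symmetric time interval. The maximal ergodic inequality gives
$$\mu(\mathbb T^d\setminus P)\le10\,\mu(L_M)/\alpha.$$
If $h_\mu(f)>h-\min(B,\alpha/40)$, Proposition 4.3 now gives $\mu(P)\ge1/2$. Hence $f$ is strongly positively recurrent.

Condition (H3) with $j=0$ says that $J>1/\eta$, so $h>0$ by (5). By Theorem 2.3, a measure of maximal entropy $\mu_f$ exists.

If $\max\phi-\min\phi\le B$, the variational principle shows that every ergodic equilibrium state of $\phi$ has entropy at least $h-B$. By Theorems A and 2.2 there is at most one. Almost all ergodic components of an equilibrium state are equilibrium states, so (3) follows. Taking $\phi=0$ completes (1).

For $p\ge1$, the ergodic components of $\mu_f$ under $f^p$ are hyperbolic measures of maximal entropy for $f^p$. They are absolutely continuous with respect to $\mu_f$. The almost everywhere statement in Theorem A shows that they are homoclinically related for $f^p$, so they coincide. Thus $\mu_f$ is totally ergodic, and Theorems 2.2 and 2.3 give (2).

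For (4), recall from [LY] that $h=\sum_{i\le k}\gamma_i\lambda_i$, where $0\le\gamma_i\le1$ and $\sum_{i\le k}\gamma_i$ is the unstable dimension of $\mu_f$. By (5) and (10),
$$\sum_{i\le k}(1-\gamma_i)\lambda_i=S_k-h\le C_1,\qquad\lambda_k\ge|\log\eta|-C_1.$$
So the unstable dimension is at least $k-C_1/(|\log\eta|-C_1)$. When $f$ preserves Lebesgue measure, the negative exponents sum to $-S_k$, and the same argument bounds the stable dimension. The two dimensions add up to $\dim_H\mu_f$ by [BPS]. ∎

## 5. Proof of Corollaries C and D

Since $\mathcal U(c,\eta)$ is $C^2$ open, it suffices to verify Definition 1.1 with $c$ fixed and $\eta$ arbitrarily small.

*Proof of Corollary C.* Take $E^+=\mathbb R^n\times\{0\}$ and $E^-=\{0\}\times\mathbb R^n$, and put $\kappa=\|\mathbf K^{-1}\|\le1$. Then $DF=HT$, where
$$H=\begin{pmatrix}\mathbf K&0\\0&I\end{pmatrix},\qquad T=\begin{pmatrix}D\Phi+\mathbf K^{-1}(2I+D\Psi)&-\mathbf K^{-1}\\ I&0\end{pmatrix}.$$
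The matrix $T$ is bounded in $C^1$, independently of $\mathbf K$. Its first $n$ rows are $(D\Phi,0)+O(\kappa)$, so
$$\Pi\,\Lambda^nT=(\det D\Phi)\,\Pi+O(\kappa).$$
The block form of $H$ gives
$$\|\Lambda^nH-(\det\mathbf K)\Pi\|\le\kappa|\det\mathbf K|,\qquad\|\Lambda^jH\|\le\kappa|\det\mathbf K|\quad(j<n).$$

Set $J=C_0|\det\mathbf K|$ and $a(x,y)=C_0^{-1}\operatorname{sign}(\det\mathbf K)\det D\Phi(x)$, where $C_0$ is large and depends only on $\Phi$ and $\Psi$. Then (H1) holds with $c$ independent of $\mathbf K$. Condition (H2) holds with $\eta=O(\kappa)$, and so does (H3) for $j<n$.

Finally, $\det DF=1$, and the matrix $DF^{-1}$ is conjugate to $DF$ by the isometry exchanging the two factors. Hence $\|\Lambda^jDF\|=\|\Lambda^{2n-j}DF\|$, which gives (H3) for $j>n$. ∎

*Proof of Corollary D.* Let $e^u,e^s$ be the expanding and contracting eigenvectors of $A$, and let $\lambda>1$ be its spectral radius. Declare the basis $(\partial_x,e^u,\partial_y,e^s)$ orthonormal. Let $E^+$ be spanned by its first two vectors and $E^-$ by the last two. In this basis
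$$Df_q=\begin{pmatrix}2+q\cos2\pi x&O(\lambda^q)&-1&O(\lambda^{-q})\\0&\lambda^{2q}&0&0\\1&0&0&0\\0&0&0&\lambda^{-2q}\end{pmatrix},$$
and only the first entry depends on the point.

The upper left minor of order two is $(2+q\cos2\pi x)\lambda^{2q}$. Every other minor of order at most two is $O(\lambda^{2q})$. Also $\det Df_q=1$ and $\|\Lambda^3Df_q\|=\|Df_q^{-1}\|=O(\lambda^{2q})$. Definition 1.1 therefore holds with
$$J=C_0\,q\lambda^{2q},\qquad a=C_0^{-1}\cos2\pi x,\qquad\eta=O(1/q),$$
for a large constant $C_0$. ∎
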